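\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\LT}[1]{L_{#1,d}^{\mathrm{cl}}}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Ferromagnetism of the repulsive Fermi gas]{Ferromagnetism of the repulsive Fermi gas at positive temperature and Stoner's criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider spin-$\frac12$ fermions in $\R^d$, $d\geq2$, with a repulsive pair potential $w$ of finite range acting between opposite spins. For $d\geq3$ we prove that the gas is ferromagnetic at high density, at all temperatures below a fixed fraction of the Fermi temperature. For $d=2$ the same is true if $\int w>4\pi$. Hard spheres are included. For weak potentials of long but finite range we prove that Stoner's criterion implies spontaneous magnetization, close to the mean-field value. The proof bounds the perimeter of the spin domains by comparing a Berezin-type inequality with the Weyl asymptotics of a competitor.
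\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
If the particles of a Fermi gas repel those of opposite spin, the gas can lower its interaction energy by aligning its spins. The price is kinetic energy. Stoner's mean-field theory~\cite{Stoner} predicts that the spins align when the coupling constant times the density of states exceeds one. For hard spheres, Monte Carlo computations indicate a ferromagnetic phase at sufficiently high density~\cite{CRT,PBGT}.

To our knowledge it has remained open whether this continuum gas is ferromagnetic at any positive temperature, for any potential of finite range. The usual tools do not apply: the path integral has signs, no reflection positivity is known, and the expected phases are gapless. Here we prove that the ferromagnetic phase exists. We do so by bounding the perimeter of the region occupied by one spin direction.

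Let $d\geq2$ and let $w\colon\R^d\to[0,\infty]$ be even and measurable, with bounded support. For a large integer $L$ we place $N_\up$ fermions at points $x_i$ and $N_\dn$ fermions at points $y_j$ of the torus $(\R/L\Z)^d$. Their Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{i=1}^{N_\up}(-h^2\Delta_{x_i}-\mu)+\sum_{j=1}^{N_\dn}(-h^2\Delta_{y_j}-\mu)+\sum_{i,j}w(x_i-y_j),
\end{equation}
with $h,\mu>0$. It acts on functions which are antisymmetric in the $x_i$ and in the $y_j$. We define $H$ by its quadratic form, on the closure of the form domain, and take the direct sum over all $N_\up,N_\dn\geq0$. The Gibbs state at temperature $T>0$ is
\[
\langle A\rangle=Z^{-1}\Tr(Ae^{-H/T}),\qquad Z=\Tr e^{-H/T}.
\]
By symmetry $\langle N_\up-N_\dn\rangle=0$. The question is whether $|N_\up-N_\dn|$ is nevertheless of the order of the volume. We write $N_{\max}$ and $N_{\min}$ for the larger and the smaller of $N_\up,N_\dn$.

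The pressure of one free species with $h=1$ and chemical potential $s$ is
\[
p_T(s)=\frac{T}{(2\pi)^d}\int_{\R^d}\log\bigl(1+e^{(s-|\xi|^2)/T}\bigr)\,d\xi,\qquad p_0(s)=\LT1 s_+^{1+d/2}.
\]
Here $\LT\gamma=\Gamma(\gamma+1)/((4\pi)^{d/2}\Gamma(\gamma+1+d/2))$, so that $p_0'(s)=\LT0s_+^{d/2}$.

\subsection{Main results}
Our first theorem concerns a fixed potential. It applies to hard spheres in every dimension $d\geq 2$.

\begin{theorem}\label{thm:fixed}
Let $h=1$ and let $w$ be lower semicontinuous with $w(0)>0$. If $d=2$, assume also that $\int w>4\pi$. For every $\eps>0$ there are $\mu_0,\vartheta,L_0>0$ such that
\[
\Bigl\langle\Bigl|\frac{N_{\max}}{L^d}-\LT0\mu^{d/2}\Bigr|+\frac{N_{\min}}{L^d}\Bigr\rangle\leq\eps\mu^{d/2}
\]
whenever $\mu\geq\mu_0$, $0<T\leq\vartheta\mu$ and $L\geq L_0$.
\end{theorem}

The second theorem locates the transition when the potential is weak and its range is long compared with the wavelength. Let $v\geq0$ be even, continuous and compactly supported, with $v(0)>0$, and put $g=\int v$. Fix $\mu>0$ and $T_0\geq0$, write $p=p_{T_0}$, and define $u_0$ by $u_0+gp'(u_0)=\mu$. \emph{Stoner's criterion} is the inequality
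\begin{equation}\label{eq:Stoner}
gp''(u_0)>1.
\end{equation}
When it holds, the mean-field equations
\begin{equation}\label{eq:MF}
a=p'(\mu-gb),\qquad b=p'(\mu-ga)
\end{equation}
have exactly one solution $(a_*,b_*)$ with $a_*>b_*$, see Lemma~\ref{lem:MF}. When $gp''(u_0)<1$ we set $a_*=b_*=p'(u_0)$.

\begin{theorem}\label{thm:Stoner}
Let $w=h^dv$ and assume that $gp''(u_0)\neq1$. For every $\eps>0$ there are $\eta,L_0>0$ such that
\begin{equation}\label{eq:main}
\Bigl\langle\Bigl|\frac{h^dN_{\max}}{L^d}-a_*\Bigr|+\Bigl|\frac{h^dN_{\min}}{L^d}-b_*\Bigr|\Bigr\rangle\leq\eps
\end{equation}
whenever $0<h\leq\eta$, $T>0$, $|T-T_0|\leq\eta$ and $L\geq L_0$.
\end{theorem}

The point is that $\eta$ does not depend on $L$. We therefore obtain a phase transition at fixed $h$, that is, for an interaction of finite range. Let
\[
P(B)=\limsup_{L\to\infty}\frac{T}{L^d}\log\Tr e^{-(H-B(N_\up-N_\dn))/T}
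\]
be the pressure in a Zeeman field $B$.

\begin{corollary}\label{cor:kink}
In the setting of Theorem~\ref{thm:fixed} let $m=(\LT0-\eps)\mu^{d/2}$. In that of Theorem~\ref{thm:Stoner}, under~\eqref{eq:Stoner}, let $m=(a_*-b_*-\eps)h^{-d}$. Then
\[
P(B)\geq P(0)+m|B|\qquad\text{for all }B\in\R.
\]
In particular, for small $\eps$ the pressure is not differentiable at $B=0$.
\end{corollary}

Theorem~\ref{thm:fixed}, and Theorem~\ref{thm:Stoner} with $T_0=0$, are uniform as $T\to0$. They thus hold for the uniform mixture of ground states as well. Theorem~\ref{thm:Stoner} also shows that the threshold $4\pi$ in Theorem~\ref{thm:fixed} is sharp. Indeed, let $d=2$ and let $w$ be continuous with $w(0)>0$ and $\int w<4\pi$. Dividing $H$ by $\mu$ we find that the relative polarization tends to zero as $\mu\to\infty$ and $T/\mu\to0$.

\subsection{Related results and further questions}
Our use of Berezin's inequality echoes Larson's proof that convex maximizers of Riesz means converge to minimizers of the perimeter~\cite{Larson}; see~\cite{FL} for later developments. That proof combines two estimates. One is an upper bound of Berezin type, valid for all shapes, with the sharp volume term and a negative term proportional to the perimeter. The other is a Weyl-type lower bound for a single competitor. The volume terms cancel, and what remains is a bound for the perimeter.

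We make a similar comparison, with the Gibbs variational principle in place of maximality. In our setting the perimeter term is produced by the repulsion. There are two further differences. The comparison has to be carried out near one interface, while the rest of the system stays unknown. Moreover, the shape is now an observable which does not commute with $H$, so that a bound for the free energy is not yet a bound for a probability.

On the lattice, Freericks, Lieb and Ueltschi~\cite{FLU} used a two-term bound for eigenvalue sums to prove segregation when one species is immobile. Ueltschi~\cite{Ueltschi} allowed that species a small hopping. Their segregation theorems concern the limit of zero temperature. Rigorous examples of ferromagnetism in Hubbard models are reviewed in~\cite{Tasaki}. For the continuum gas, precise asymptotics are known at low density~\cite{LSS,Seiringer}, where the gas is unpolarized to leading order.

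The classical analogue of~\eqref{eq:H} with hard cores is the Widom--Rowlinson model. Its phase transition was proved by Ruelle~\cite{Ruelle}, and we borrow his idea of exchanging the species inside a contour and refilling the contour. The closest quantum results that we know of are those of Cassandro and Picco~\cite{CPicco} and Ioffe~\cite{Ioffe}. They treat Boltzmann statistics, for which the path integral is positive.

Lieb~\cite{Lieb} justified mean-field theory for quantum gases in the limit of infinite range. That limit does not give a transition at any finite range. Transitions at finite range were obtained for classical systems in~\cite{BZ,CPres,LMP}, and our coarse-graining and contours are modelled on that theory, see~\cite{Presutti}.

Our proof uses that only opposite spins interact, so that the broken symmetry is discrete. It says nothing about spin-independent potentials, for which the symmetry is $\mathrm{SU}(2)$. We have not tried to make the constants explicit. Finally, for $gp''(u_0)<1$ we prove only that the magnetization is small, not that it vanishes.

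\subsection{Structure of the paper}
In Section~\ref{sec:prel} we analyse the mean-field energy and state our main estimate, Proposition~\ref{prop:main}. In Section~\ref{sec:contours} we deduce from it that large interfaces are unlikely, and in Section~\ref{sec:proofs} we prove the main results. Section~\ref{sec:twoterm} contains the proof of Proposition~\ref{prop:main}.

\section{Notation and preliminaries}\label{sec:prel}

Let $v,\mu,T_0$ be as in Theorem~\ref{thm:Stoner}. In order to treat both theorems at once we prove~\eqref{eq:main} under either of the following assumptions:
\begin{enumerate}
\item[(A)] $w=h^dv$.
\item[(B)] $T_0=0$, $b_*=0$, $w\geq h^dv$, and $w$ vanishes outside a bounded set which is independent of $h$.
\end{enumerate}
For an integer $n\geq1$, the substitution $(L,h,v,w)\mapsto(nL,nh,n^{-d}v(\cdot/n),w(\cdot/n))$ preserves the problem. We may therefore assume that $v>0$ on $[-3,3]^d$. We fix an integer $R$ such that $v$ and $w$ vanish outside $[1-R,R-1]^d$, and take $L$ large compared with $R$.

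The letters $c,C$ denote positive constants which depend only on $d,v,\mu,T_0,R$. Constants written $C_\delta$ may also depend on the parameter $\delta$ introduced next.

\subsection{Blocks and cells}
We divide the torus into unit cubes $Q$, called \emph{blocks}. The distance between blocks is the $\ell^\infty$-distance of their centres, and blocks at distance one are \emph{adjacent}. Connectedness refers to this adjacency. An \emph{edge} is a pair of blocks with a common face. For a set $S$ of blocks, $|S|$ is its cardinality and $S^k$ is the set of blocks within distance $k$ of $S$.

Each block is divided into \emph{cells} of side $\delta$, where $1/\delta\geq2$ is an integer. We label a cell by its centre $z$, and write $z\in S$ if it lies in a block of $S$. Let $q_z^\pm$ be the open cube with centre $z$ and side $\delta(1\pm\delta)$. Then $q_z^-\cap q_{z'}^+=\emptyset$ for $z\neq z'$. Fix Lipschitz functions $\theta_z\geq0$, vanishing outside $q_z^+$, with $\sum_z\theta_z^2=1$ and $\sum_z|\nabla\theta_z|^2\leq C_\delta$. The local densities are
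\[
a_z=(h/\delta)^d\sum_i\theta_z(x_i)^2,\qquad b_z=(h/\delta)^d\sum_j\theta_z(y_j)^2.
\]
The Gibbs state induces a probability measure $\mathbb P$ on particle configurations, and we regard $a_z,b_z$ as random variables.

Set $J(z,z')=v(z-z')/\sum_{z''}v(z-z'')$ and $J(z,A)=\sum_{z'\in A}J(z,z')$. The kernel $J$ is symmetric and its rows sum to one. For $x\in q_z^+$ and $y\in q_{z'}^+$ we have
\begin{equation}\label{eq:vJ}
|v(x-y)-g\delta^{-d}J(z,z')|\leq\omega(\delta),
\end{equation}
where $\omega(\delta)\to0$ as $\delta\to0$. If the blocks of $z$ and $z'$ are at distance greater than $R$, then $v(x-y)$, $w(x-y)$ and $J(z,z')$ all vanish. If $z,z'\in Q^1$ for some block $Q$, then $J(z,z')\geq c\delta^d$.

\subsection{Weyl asymptotics and Berezin's inequality}
Let $\Omega$ be an open cube and $-\Delta_\Omega$ its Dirichlet Laplacian. Berezin's inequality~\cite{Berezin} states that $h^d\Tr(-h^2\Delta_\Omega-s)_-\leq|\Omega|p_0(s)$, and by Weyl's law the left side tends to the right side as $h\to0$. Let $k_T(t)=(4T)^{-1}\cosh^{-2}(t/2T)$. Then $p_T=p_0*k_T$, and the free gas in $\Omega$ satisfies
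\[
\Pi_\Omega(s):=T\log\Tr e^{-d\Gamma(-h^2\Delta_\Omega-s)/T}=\int_\R\Tr(-h^2\Delta_\Omega-s-t)_-\,k_T(t)\,dt,
\]
where $d\Gamma$ denotes fermionic second quantization. Hence
\begin{equation}\label{eq:Berezin}
h^d\,\Pi_\Omega(s)\leq|\Omega|\,p_T(s).
\end{equation}
Moreover, as $(h,T)\to(0,T_0)$,
\begin{equation}\label{eq:Weyl}
h^d\,\Pi_\Omega(s)\to|\Omega|\,p(s),\qquad h^d\,\Pi'_\Omega(s)\to|\Omega|\,p'(s).
\end{equation}
The first limit follows by dominated convergence. The second follows from the first, since $\Pi_\Omega$ is convex and $p$ is differentiable.

\subsection{The mean-field energy}
We truncate the mean-field energy so as to make it Lipschitz. Let $M=p'(\mu)+1$, $K=\mu+gM+1$ and $\bar a=\min\{a,M\}$. For $a,b\geq0$ define
\[
f(a)=\max_{|s|\leq K}\bigl(sa-p(s)\bigr),\qquad\varphi(a)=f(a)-\mu a,\qquad\Phi(a,b)=\varphi(a)+\varphi(b)+g\bar a\bar b,
\]
and $\Psi=\Phi-\min\Phi$. For $|s|<K$ the function $D(a;s)=f(a)-sa+p(s)$ is convex and non-negative. It vanishes only at $a=p'(s)$ and grows linearly at infinity. We put
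\[
u_1=\mu-gb_*,\qquad u_2=\mu-ga_*,\qquad D_i=D(\,\cdot\,;u_i),
\]
and $D_+(a,b)=D_1(a)+D_2(b)$, $D_-(a,b)=D_+(b,a)$.

\begin{lemma}\label{lem:MF}
If~\eqref{eq:Stoner} holds, then~\eqref{eq:MF} has exactly one solution with $a>b$. Whenever $gp''(u_0)\neq1$, the minimizers of $\Phi$ are $(a_*,b_*)$ and $(b_*,a_*)$, and
\begin{equation}\label{eq:coercive}
\Psi\geq c\min\{D_+,D_-\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\varphi$ increases strictly and at least linearly beyond $p'(\mu)$, minimizers exist and lie in $[0,p'(\mu)]^2$. Minimizing in one variable at a time shows that they solve~\eqref{eq:MF}. Put $F(s)=\mu-gp'(s)$. Solutions of~\eqref{eq:MF} correspond to pairs $u=\mu-gb$, $u'=\mu-ga$ with $u=F(u')$ and $u'=F(u)$. If $a=b$, then $u=u'=u_0$. If $a>b$, then $u'<u_0<u$ and
\begin{equation}\label{eq:avg}
g\,\frac{p'(u)-p'(u')}{u-u'}=1.
\end{equation}

We claim that~\eqref{eq:avg} implies
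\begin{equation}\label{eq:nondeg}
g^2p''(u)p''(u')<1.
\end{equation}
If $d=2$ and $T_0=0$, then $p'(s)=s_+/4\pi$ and $g\neq4\pi$. Thus $u'<0<u$ and $p''(u')=0$. In all other cases $p\in C^2$, and $p''$ is strictly increasing where it is positive. It is also log-concave, being either a multiple of $s_+^{d/2-1}$ or the convolution of such a function with the log-concave function $k_{T_0}$. If $p''(u')=0$ there is nothing to prove. Otherwise the mean of $p''$ over $[u',u]$ is at least
\[
\int_0^1p''(u)^tp''(u')^{1-t}\,dt>\sqrt{p''(u)p''(u')},
\]
which proves the claim.

Thus $F\circ F$ has derivative less than one at each fixed point other than $u_0$. Two consecutive fixed points of a continuous function cannot both have this property. Hence there is at most one fixed point in $(u_0,\infty)$, and there is none if $gp''(u_0)<1$. If~\eqref{eq:Stoner} holds, then as $t\to0$
\[
\Phi\bigl(p'(u_0+t),p'(u_0-t)\bigr)-\Phi\bigl(p'(u_0),p'(u_0)\bigr)=p''(u_0)\bigl(1-gp''(u_0)\bigr)t^2+o(t^2),
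\]
so the symmetric solution is not a minimizer. This identifies the minimizers.

In both cases $g^2p''(u_1)p''(u_2)<1$. Choose $\lambda_i>p''(u_i)$ with $g^2\lambda_1\lambda_2<1$. Taking $s=u_1+(a-a_*)/\lambda_1$ in the definition of $f$ gives $D_1(a)\geq(a-a_*)^2/2\lambda_1$ for $a$ near $a_*$. Similarly $D_2(b)\geq(b-b_*)^2/2\lambda_2$ for $b$ near $b_*$. Therefore, near $(a_*,b_*)$,
\[
\Psi(a,b)=D_+(a,b)+g(a-a_*)(b-b_*)\geq\bigl(1-g\sqrt{\lambda_1\lambda_2}\bigr)D_+(a,b).
\]
The point $(b_*,a_*)$ is symmetric. Away from these points~\eqref{eq:coercive} follows from continuity and the linear growth of $\Psi$ and $D_\pm$.
\end{proof}

For later use we record that, for all $a\geq0$,
\begin{equation}\label{eq:D1}
D_1(a)=\varphi(a)+\varphi(b_*)+gab_*-\min\Phi.
\end{equation}

For a set $Y$ of blocks let $e_\pm(Y)=\delta^d\sum_{z\in Y}D_\pm(a_z,b_z)$. The \emph{excess} of a block $Q$ is
\[
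e(Q)=\min\{e_+(Q^1),e_-(Q^1)\}.
\]
Its \emph{label} $\ell(Q)\in\{+,-\}$ is the sign which attains the minimum, with $+$ in case of a tie. We write $e(Y)=\sum_{Q\in Y}e(Q)$. If $\sigma$ assigns a sign to each block, we write $e_\sigma(Y)=\sum_{Q\in Y}e_{\sigma(Q)}(Q)$. Note that $e_\ell(Y)\leq e(Y)$. By the linear growth of $D_\pm$,
\begin{equation}\label{eq:n}
n(Y):=\delta^d\sum_{z\in Y}(a_z+b_z)\leq C\bigl(|Y|+e(Y)\bigr).
\end{equation}
If $a_*>b_*$, then $D_1$ and $D_2$ have no common zero, and we fix $\zeta>0$ with
\begin{equation}\label{eq:zeta}
D_1+D_2\geq2\zeta.
\end{equation}

\begin{lemma}\label{lem:block}
For every block $Q$,
\[
\delta^d\sum_{z,z'\in Q^1}J(z,z')\Psi(a_z,b_{z'})\geq c\,e(Q).
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:coercive}, the left side is at least $c$ times the average of $\min_\pm D_\pm(a_z,b_{z'})$ over $z,z'\in Q^1$. If $a_*=b_*$ this is the claim. Otherwise let $D_0=\min\{D_1,D_2\}$, and note that $D_1,D_2\leq C(1+D_0)$. Call a density \emph{high} if $D_1\leq D_2$ there, and \emph{low} otherwise. We always have $\min_\pm D_\pm(a,b)\geq D_0(a)+D_0(b)$. By~\eqref{eq:zeta}, $\min_\pm D_\pm(a,b)\geq\zeta$ if $a$ and $b$ are both high or both low.

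Let $\alpha$ be the fraction of cells in $Q^1$ where $a_z$ is low, and $\beta$ the fraction where $b_z$ is high. After exchanging the species we may assume that $\alpha+\beta\leq1$. The fraction of pairs $(a_z,b_{z'})$ which are both high or both low is $\alpha+\beta-2\alpha\beta\geq(\alpha+\beta)/2$. So the average is at least
\[
c\Bigl(\alpha+\beta+\delta^d\sum_{z\in Q^1}\bigl(D_0(a_z)+D_0(b_z)\bigr)\Bigr)\geq c\,e_+(Q^1).\qedhere
\]
\end{proof}

\subsection{A two-term bound}
Let $S$ be a non-empty set of blocks and let $\sigma$ assign a sign to each block. We call $(S,\sigma)$ \emph{admissible} if $\sigma(Q)=\sigma(Q')$ whenever $Q,Q'\notin S$ are at distance at most $R$. Put $S^\circ=\{Q:Q^1\subset S\}$ and $\tau=1/(T_0+1)$.

\begin{proposition}\label{prop:main}
Assume \textup{(A)} or \textup{(B)}. There is a constant $c_1>0$ with the following property. For every $\eps>0$ there are $\delta,\eta>0$ such that, for $h\leq\eta$, $|T-T_0|\leq\eta$ and every admissible pair $(S,\sigma)$,
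\[
\Bigl\langle\exp\Bigl(\tau h^{-d}\Bigl[c_1e(S^\circ)-e_\sigma(S^{2R}\setminus S)-\eps\bigl(|S^{2R}|+e(S^{2R})\bigr)\Bigr]\Bigr)\Bigr\rangle\leq1.
\]
\end{proposition}

The term $e(S^\circ)$ plays the role of the perimeter. Indeed, let $a_*>b_*$ and let $Q,Q'$ be adjacent blocks with different labels. Then, by~\eqref{eq:zeta},
\begin{equation}\label{eq:perimeter}
e(Q)+e(Q')\geq e_+(Q)+e_-(Q)\geq4\zeta.
\end{equation}
The term $e_\sigma(S^{2R}\setminus S)$ is the cost of making the comparison only inside $S$.

\section{Bounds for interfaces}\label{sec:contours}

In this section we assume~\eqref{eq:Stoner}. Call a block \emph{bad} if $e(Q)>\zeta$. An edge is \emph{broken} for a sign function if the function takes different values on its two blocks. By~\eqref{eq:perimeter}, every edge which is broken for $\ell$ contains a bad block.

Let $r=2R+1$. Fix an integer $j_0$ so large that $k=j_0r$ satisfies
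\begin{equation}\label{eq:k}
(1+c_1/2)^{j_0-1}>1+(2k+1)^d.
\end{equation}
For a non-empty set $X$ of blocks, let $\mathcal A(X)$ be the following event: $X$ is the set of bad blocks in $X^k$, and $\ell$ agrees on $X^k$ with a sign function $\sigma$ on the torus all of whose broken edges meet $X$.

\begin{lemma}\label{lem:Peierls}
Let $\eps$ be sufficiently small and let $\delta$ be as in Proposition~\ref{prop:main}. If $h$ and $|T-T_0|$ are small enough, then $\mathbb P(\mathcal A(X))\leq\exp(-ch^{-d}|X|)$ for all $X$.
\end{lemma}

\begin{proof}
We choose where to cut by a slicing argument of De Giorgi type. On $\mathcal A(X)$ we have $e(X)\geq\zeta|X|$, and no block of $X^k\setminus X$ is bad. Hence
\[
e(X^k)\leq\bigl(1+(2k+1)^d\bigr)e(X).
\]
By~\eqref{eq:k} there must be $j\in\{1,\dots,j_0-1\}$ with
\[
e\bigl(X^{(j+1)r}\setminus X^{jr}\bigr)\leq\tfrac{c_1}2\,e(X^{jr}).
\]
Let $S=X^{jr+1}$. Then $S^\circ\supset X^{jr}$ and $S^{2R}=X^{(j+1)r}\subset X^k$. If $Q\notin S$, then $Q^R$ does not meet $X$, so $\sigma$ is constant on $Q^R$. Thus $(S,\sigma)$ is admissible.

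Since $\sigma=\ell$ on $X^k$, the square bracket in Proposition~\ref{prop:main} is at least
\[
\tfrac{c_1}2\,e(X)-C\eps\,e(X)\geq\tfrac{c_1}4\,\zeta|X|
\]
for small $\eps$. We apply Markov's inequality for each fixed pair $(j,\sigma)$. A sign function is determined by its broken edges and one of its values, so there are at most $2j_0\,4^{d|X|}$ pairs. For small $h$ this factor is absorbed by the exponential.
\end{proof}

\begin{lemma}\label{lem:order}
Under the assumptions of Lemma~\ref{lem:Peierls} there is a random sign $\ell_\infty$ such that $\mathbb P(\ell(Q)\neq\ell_\infty)\leq\exp(-ch^{-d})$ for every block $Q$.
\end{lemma}

\begin{proof}
A \emph{contour} is a connected component $\Gamma$ of the $k$-neighbourhood of the set of bad blocks. If $X_\Gamma$ is the set of its bad blocks, then $\Gamma=X_\Gamma^k$. Call $\Gamma$ \emph{small} if it lies in a box with sides at most $L/2$, and \emph{large} otherwise.

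Let $E_\Gamma$ be the set of edges which are broken for $\ell$ and meet $X_\Gamma$. Each elementary square of the block lattice contains an even number of edges broken for $\ell$, and these all belong to one contour. So each square contains an even number of edges of $E_\Gamma$. If $\Gamma$ is small we may lift it to $\Z^d$, where it follows that $E_\Gamma$ is the set of broken edges of a sign function $\sigma_\Gamma$. Since $d\geq2$, the complement of a box is connected. We can thus normalize $\sigma_\Gamma=+$ outside the smallest box containing $\Gamma$, and regard $\sigma_\Gamma$ as a function on the torus.

The broken edges of $\ell\sigma_\Gamma$ lie at distance at least $k$ from $\Gamma$, so $\ell\sigma_\Gamma$ is constant on $\Gamma$. Hence $\mathcal A(X_\Gamma)$ occurs, with $\sigma=\pm\sigma_\Gamma$. For the same reason $\sigma_\Gamma$ is constant on every other contour. It equals $+$ on the large ones, since they do not fit in the box.

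Now let $\sigma_\infty=\ell\prod_{\Gamma\text{ small}}\sigma_\Gamma$. Its broken edges are those of the large contours, and it agrees with $\ell$ on these contours. If there are large contours, then $\mathcal A(X)$ therefore occurs for the union $X$ of their bad sets. If there are none, then $\sigma_\infty$ is constant. We let $\ell_\infty$ be this constant, and put $\ell_\infty=+$ in the first case.

The number of sets $X$ of $\nu$ blocks which contain a given block and for which $X^k$ is connected is at most $C^\nu$. Such a set $X^k$ has diameter at most $C\nu$. By Lemma~\ref{lem:Peierls}, the probability that there is a large contour is at most
\[
\sum_{i\geq1}\Bigl(L^d\sum_{\nu\geq cL}C^\nu e^{-ch^{-d}\nu}\Bigr)^i.
\]
If there is no large contour and $\ell(Q)\neq\ell_\infty$, then $Q$ lies in the box of a small contour. This has probability at most $\sum_{\nu\geq1}(C\nu)^dC^\nu e^{-ch^{-d}\nu}$. For small $h$ both sums are at most $e^{-ch^{-d}}$, uniformly in $L$.
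\end{proof}

\section{Convergence of the densities}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:Stoner}]
We prove~\eqref{eq:main} under either (A) or (B). Use Proposition~\ref{prop:main} with a small parameter $\eps'$ in place of $\eps$, and let $S$ be the set of all blocks. By Jensen's inequality,
\[
\langle e(S)\rangle\leq C\eps'L^d.
\]
Let $\rho_+=(a_*,b_*)$ and $\rho_-=(b_*,a_*)$, and let $\|\cdot\|$ be the $\ell^1$-norm on $\R^2$. The function $D_\pm$ vanishes only at $\rho_\pm$ and grows linearly. So there is $C_\eps$ with $\|(a,b)-\rho_\pm\|\leq\eps/2+C_\eps D_\pm(a,b)$. Since $h^d(N_\up,N_\dn)=\delta^d\sum_z(a_z,b_z)$, we obtain
\[
\Bigl\langle\Bigl\|\frac{h^d}{L^d}(N_\up,N_\dn)-\frac1{L^d}\sum_Q\rho_{\ell(Q)}\Bigr\|\Bigr\rangle\leq\frac\eps2+CC_\eps\eps'.
\]
If $a_*=b_*$ we are done upon choosing $\eps'$ small. If $a_*>b_*$, Lemma~\ref{lem:order} allows us to replace the average of $\rho_{\ell(Q)}$ by $\rho_{\ell_\infty}$, with an error of at most $Ce^{-ch^{-d}}$. The quantity averaged in~\eqref{eq:main} is the distance from $h^dL^{-d}(N_\up,N_\dn)$ to $\{\rho_+,\rho_-\}$. Choosing first $\eps'$ and then $\eta$ small completes the proof.
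\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
The operator $H/\mu$ has the form~\eqref{eq:H} with $h=\mu^{-1/2}$, chemical potential $1$ and potential $h^2w$. The temperature becomes $T/\mu$. We verify (B), with $T_0=0$.

If $d=2$, lower semicontinuity provides $v\leq w$ as in Theorem~\ref{thm:Stoner} with $g>4\pi$. Then $gp''(u_0)=g/4\pi>1$. If $d\geq3$, then $w$ is bounded below by a positive constant on some ball about the origin. Any fixed $v$ supported in this ball satisfies $h^2w\geq h^dv$ for small $h$. Here $gp''(u_0)=\frac d2(1-u_0)/u_0$, and $u_0\to0$ as $g\to\infty$. We choose $g$ so large that~\eqref{eq:Stoner} holds and $g\LT0>1$.

In both cases $g\LT0>1$, so $(\LT0,0)$ solves~\eqref{eq:MF}. Thus $a_*=\LT0$ and $b_*=0$, and~\eqref{eq:main} is the assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kink}]
We use the argument of Griffiths~\cite{Griffiths}. The operator $\mathcal M=N_\up-N_\dn$ commutes with $H$, its distribution is symmetric, and $\langle|\mathcal M|\rangle\geq mL^d$. Hence
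\[
\langle e^{B\mathcal M/T}\rangle\geq\tfrac12\langle e^{|B\mathcal M|/T}\rangle\geq\tfrac12e^{|B|mL^d/T}.
\]
Take logarithms and let $L\to\infty$.
\end{proof}

\section{Proof of the two-term bound}\label{sec:twoterm}

\subsection{From free energies to probabilities}
The Golden--Thompson inequality bounds $\langle e^W\rangle$ from below by a ratio of partition functions, whereas we need a bound from above. We obtain one by applying Davies's method of exponential weights~\cite{Davies} to antisymmetric tensor powers.

\begin{lemma}\label{lem:tilt}
Let $W$ be a real Lipschitz function of the particle positions, symmetric in each species, with $|W|+|\nabla W|^2$ bounded by a multiple of $1+N_\up+N_\dn$. Let $0<\tau\leq1/T$ and $H_W=H-W-h^2\tau^2|\nabla W|^2$. Then
\[
\langle e^{\tau W}\rangle\leq\bigl(Z^{-1}\Tr e^{-H_W/T}\bigr)^{\tau T}.
\]
\end{lemma}

\begin{proof}
First fix $N_\up$ and $N_\dn$. Then $H$ has compact resolvent, and $e^{tW}$ preserves its form domain. Let $G_t=e^{tW}e^{-tH}$ and $\psi_t=G_t\psi$. For $\chi\in H^1$ we have
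\[
\operatorname{Re}\,\bigl(\nabla(e^{2tW}\chi),\nabla\chi\bigr)=\|\nabla(e^{tW}\chi)\|^2-t^2\bigl\||\nabla W|e^{tW}\chi\bigr\|^2.
\]
With $\chi=e^{-tH}\psi$ this gives, for $0<t\leq\tau$,
\[
\frac d{dt}\|\psi_t\|^2=-2\bigl(\psi_t,(H-W-h^2t^2|\nabla W|^2)\psi_t\bigr)\leq-2(\psi_t,H_W\psi_t).
\]
The same computation applies on the $\nu$-fold antisymmetric tensor power of the Hilbert space, with each of $H$, $W$, $H_W$ replaced by its sum over the factors. It shows that
\[
\|\wedge^\nu G_t\|\leq e^{-t(E_1+\dots+E_\nu)},
\]
where $E_1\leq E_2\leq\dots$ are the eigenvalues of $H_W$. So the product of the $\nu$ largest singular values of $G_t$ is at most the corresponding product for $e^{-tH_W}$, for every $\nu$. It follows that $\|G_t\|_q\leq\|e^{-tH_W}\|_q$ in every Schatten norm~\cite[Chapter~1]{Simon}.

Put $\beta=1/T$. By H\"older's inequality with exponents $2\beta/\tau$ and $2\beta/(\beta-\tau)$,
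\[
\Tr(e^{\tau W}e^{-\beta H})=\bigl\|G_{\tau/2}\,e^{-(\beta-\tau)H/2}\bigr\|_2^2\leq\bigl(\Tr e^{-\beta H_W}\bigr)^{\tau/\beta}\bigl(\Tr e^{-\beta H}\bigr)^{1-\tau/\beta}.
\]
We sum over $N_\up,N_\dn$ and use H\"older's inequality once more.
\end{proof}

\subsection{The energy gain}
Fix an admissible pair $(S,\sigma)$ and $\eps\in(0,1)$. We choose $\delta\leq\eps$ with $\omega(\delta)\leq\eps$. Afterwards $\eta\leq1$ is taken small depending on $\eps$ and $\delta$. In particular $\tau\leq1/T$.

For a cell $z$ let $\sigma(z)$ be the sign of its block. Put $a_z'=a_z$ if $\sigma(z)=+$, and $a_z'=b_z$ if $\sigma(z)=-$. We shall remove both species from $S$, and the minority species from all of $S^R$. The cells from which the two species are removed are thus
\[
A_\up=S\cup\{z\in S^R:\sigma(z)=-\},\qquad A_\dn=S\cup\{z\in S^R:\sigma(z)=+\}.
\]
Let $\cP=\{(z,z'):z\in A_\up\text{ or }z'\in A_\dn\}$, and define
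\[
\cG=\delta^d\sum_{(z,z')\in\cP}J(z,z')\Psi(a_z,b_{z'})-\delta^d\sum_{z\notin S}J(z,S^R)D_1(a'_z).
\]
A pair of cells lies in $Q^1$ for at most $3^d$ blocks $Q$. Hence Lemma~\ref{lem:block} gives a constant $c_1>0$ with
\begin{equation}\label{eq:Glower}
\cG\geq c_1e(S^\circ)-e_\sigma(S^{2R}\setminus S).
\end{equation}

Next we rewrite $\cG$ as a difference of energies. Let $z\notin A_\up$. By admissibility, $J(z,A_\dn)$ equals $J(z,S^R)$ if $\sigma(z)=+$, and it is zero if $\sigma(z)=-$. The symmetric statement holds for $z\notin A_\dn$. Therefore
\[
\sum_{\cP}J(z,z')\bigl(\varphi(a_z)+\varphi(b_{z'})\bigr)=\sum_{z\in A_\up}\varphi(a_z)+\sum_{z\in A_\dn}\varphi(b_z)+\sum_{z\notin S}J(z,S^R)\varphi(a_z').
\]
We have $\delta^d\sum_{z\notin S}J(z,S^R)=|S^R|-|S|$. The last identity with $\varphi$ replaced by $1$ then gives $\delta^d\sum_\cP J=|S^R|$. Using~\eqref{eq:D1} we arrive at
\begin{equation}\label{eq:G}
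\begin{split}
\cG=\delta^d\Bigl[&\sum_{z\in A_\up}\varphi(a_z)+\sum_{z\in A_\dn}\varphi(b_z)+g\sum_\cP J(z,z')\bar a_z\bar b_{z'}\\
&-gb_*\sum_{z\notin S}J(z,S^R)a'_z\Bigr]-E_*,
\end{split}
\end{equation}
where $E_*=|S|\bigl(\varphi(a_*)+ga_*b_*\bigr)+|S^R|\varphi(b_*)$.

Errors will be measured by $\cE=|S^{2R}|+n(S^{2R})$. Fix a finite $\eps$-dense subset of $[-K,K]$. Let $\mathbf s=(s_{z,\alpha})$ be a family of points of this subset, indexed by $\alpha\in\{\up,\dn\}$ and $z\in A_\alpha$. We define $\cG_{\mathbf s}$ by replacing $\varphi(t)$ with $(s_{z,\alpha}-\mu)t-p(s_{z,\alpha})$ in the first two sums of~\eqref{eq:G}. By the definition of $f$,
\begin{equation}\label{eq:net}
\cG\leq\max_{\mathbf s}\cG_{\mathbf s}+C\eps\cE.
\end{equation}

\subsection{The competitor}
In each cube $q_z^-$ with $z\in S$ we place spin-up particles, in the Gibbs state of $d\Gamma(-h^2\Delta_{q_z^-}-u_1)$. In each $q_z^-$ with $z\in S^R$ we place spin-down particles in the same way, with $u_2$ in place of $u_1$. If $b_*=0$ we place no spin-down particles.

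By~\eqref{eq:Weyl}, for small $\eta$ each spin-up gas has $(\delta/h)^d(a_*+O(\eps))$ particles on average. Its free energy at chemical potential $\mu$ is $(\delta/h)^d(\varphi(a_*)+O(\eps))$. The same holds for the spin-down gases with $b_*$ in place of $a_*$.

Let $U$ be the convolution of $w$ with the total density of the inserted spin-down particles. Under (B) we have $U=0$. Under (A) we can use~\eqref{eq:vJ}. In both cases
\begin{equation}\label{eq:U}
0\leq U(x)\leq gb_*J(z,S^R)+C\eps\,1_{\{z\in S^{2R}\}}\qquad\text{for }x\in q_z^+.
\end{equation}

Let $H'_\out$ be the Hamiltonian~\eqref{eq:H} with Dirichlet conditions which confine the spin-up particles to $\bigcup_{z\notin S}q_z^+$ and the spin-down particles to $\bigcup_{z\notin S^R}q_z^+$, and with the external potential $U$ acting on the spin-up particles. Put $Z_\out=\Tr e^{-H'_\out/T}$.

\begin{lemma}\label{lem:lower}
For small $\eta$ we have $T\log Z\geq T\log Z_\out-h^{-d}\bigl(E_*+C\eps|S^{2R}|\bigr)$.
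\end{lemma}

\begin{proof}
In the Gibbs variational principle we use the product of the inserted gases and the Gibbs state of $H'_\out$. For each species the regions involved are disjoint, so kinetic energies and entropies add.

The inserted spin-up particles are out of range of the outer spin-down particles. The interaction of the inserted spin-down particles with the outer spin-up particles is the term $U$ in $H'_\out$. By~\eqref{eq:U}, the inserted gases interact with each other with energy at most $h^{-d}|S|(ga_*b_*+C\eps)$. Adding the free energies of the inserted gases gives the claim.
\end{proof}

\subsection{The upper bound}
Let $W=h^{-d}(\cG_{\mathbf s}-C_1\eps\cE)$, where $C_1$ is a constant to be chosen.

\begin{lemma}\label{lem:upper}
If $C_1$ is sufficiently large and $\eta$ is sufficiently small, then $\Tr e^{-H_W/T}\leq Z$ for every $\mathbf s$.
\end{lemma}

\begin{proof}
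We localize in Fock space, as in~\cite{Lewin}. For $\alpha\in\{\up,\dn\}$ put
\[
\Omega_\alpha=\bigcup_{z\notin A_\alpha}q_z^+,\qquad\Theta_\alpha=\Bigl(\sum_{z\notin A_\alpha}\theta_z^2\Bigr)^{1/2}.
\]
The map $\psi\mapsto(\Theta_\alpha\psi,(\theta_z\psi)_{z\in A_\alpha})$ is an isometry into $L^2(\Omega_\alpha)\oplus\bigoplus_{z\in A_\alpha}L^2(q_z^+)$, and it sends $H^1$ into the Dirichlet form domains. Second quantization of these two maps gives an isometry $\mathcal I$ into a tensor product of Fock spaces. On this tensor product we consider
\[
\widetilde H=H_\out+\sum_\alpha\sum_{z\in A_\alpha}d\Gamma(-h^2\Delta_{q_z^+}-s_{z,\alpha}).
\]
Here $H_\out$ is the Hamiltonian~\eqref{eq:H} with species $\alpha$ confined to $\Omega_\alpha$. It includes the potential $U$, acting on the spin-up particles in $O_+$ and on the spin-down particles in $O_-$, where
\[
O_\pm=\bigcup_{z\notin S,\ \sigma(z)=\pm}q_z^+.
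\]

By admissibility $O_+$ and $O_-$ are disjoint and out of range of each other. Thus $H_\out$ is a sum of two Hamiltonians acting on separate tensor factors. Exchanging the species in $O_-$ transforms it into $H'_\out$, so $\Tr e^{-H_\out/T}=Z_\out$. We apply Berezin's inequality~\eqref{eq:Berezin} in each cell. Since $p_T\to p$ uniformly on $[-K,K]$ as $T\to T_0$, this yields
\begin{equation}\label{eq:Htilde}
T\log\Tr e^{-\widetilde H/T}\leq T\log Z_\out+h^{-d}\Bigl(\delta^d\sum_{\alpha,z}p(s_{z,\alpha})+C\eps|S^R|\Bigr).
\end{equation}

We now compare the quadratic forms of $H$ and $\mathcal I^*\widetilde H\mathcal I$ on the form domain of $H$. Their difference consists of four terms.

\emph{Kinetic energy.} By the IMS formula, the kinetic energies differ by $h^2$ times a bounded one-body potential. It is supported in $\bigcup_{z\in S^R}q_z^+$, where $\sum_{z\in S^{2R}}\theta_z^2=1$. So this term is at least $-C_\delta h^{2-d}n(S^{2R})$.

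\emph{Chemical potentials.} These contribute exactly
\[
h^{-d}\delta^d\Bigl(\sum_{z\in A_\up}(s_{z,\up}-\mu)a_z+\sum_{z\in A_\dn}(s_{z,\dn}-\mu)b_z\Bigr).
\]

\emph{Interaction.} Write $w(x-y)=\sum_{z,z'}\theta_z(x)^2\theta_{z'}(y)^2w(x-y)$. The pairs $(z,z')\notin\cP$ give precisely the interaction in $\mathcal I^*H_\out\mathcal I$. For the pairs in $\cP$ we use $w\geq h^dv\geq0$, then $a_zb_{z'}\geq\bar a_z\bar b_{z'}$, and then~\eqref{eq:vJ}. Their contribution is at least
\[
h^{-d}\Bigl(g\delta^d\sum_\cP J(z,z')\bar a_z\bar b_{z'}-C\eps|S^R|\Bigr).
\]

\emph{External potential.} By~\eqref{eq:U} this term is at least
\[
-h^{-d}\Bigl(gb_*\delta^d\sum_{z\notin S}J(z,S^R)a_z'+C\eps\,n(S^{2R})\Bigr).
\]

It remains to estimate $\nabla W$. The function $W$ depends only on the densities in $S^{2R}$, and its derivative with respect to each of them is bounded by $C(1+C_1)(\delta/h)^d$. By the Cauchy--Schwarz inequality,
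\[
\Bigl(\sum_{z\in S^{2R}}|\nabla\theta_z^2|\Bigr)^2\leq C_\delta\sum_{z\in S^{2R}}\theta_z^2.
\]
Summing over the particles we find $|\nabla W|^2\leq C_\delta(1+C_1)^2h^{-d}n(S^{2R})$.

Take $h$ so small that $C_\delta(1+C_1)^2h^2\leq\eps$. Collecting the terms and comparing with the definition of $\cG_{\mathbf s}$, we obtain
\[
H_W\geq\mathcal I^*\widetilde H\mathcal I+h^{-d}\Bigl(\delta^d\sum_{\alpha,z}p(s_{z,\alpha})+E_*+(C_1-C)\eps\cE\Bigr),
\]
with $C$ independent of $C_1$. Let $C_1\geq C$, and use $\cE\geq|S^{2R}|$. Since $\mathcal I$ is an isometry, the min--max principle and~\eqref{eq:Htilde} give
\[
T\log\Tr e^{-H_W/T}\leq T\log Z_\out-h^{-d}\bigl(E_*+(C_1-C)\eps|S^{2R}|\bigr),
\]
with a new constant $C$. The terms $T\log Z_\out$ and $h^{-d}E_*$ are the same as in Lemma~\ref{lem:lower}. Hence the right side is at most $T\log Z$ once $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
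By Lemmas~\ref{lem:tilt} and~\ref{lem:upper}, for every $\mathbf s$,
\[
\bigl\langle\exp\bigl(\tau h^{-d}(\cG_{\mathbf s}-C_1\eps\cE)\bigr)\bigr\rangle\leq1.
\]
The number of families $\mathbf s$ is at most $(C/\eps)^{2\delta^{-d}|S^R|}$. For small $h$ this is less than $\exp(\tau h^{-d}\eps|S^R|)$. Summing over $\mathbf s$ and using~\eqref{eq:net} we find that
\[
\bigl\langle\exp\bigl(\tau h^{-d}(\cG-C\eps\cE)\bigr)\bigr\rangle\leq1.
\]
Now insert~\eqref{eq:Glower} and~\eqref{eq:n}, and replace $\eps$ by $\eps/C$. None of the conditions on $\delta$ and $\eta$ involved $L$, $S$ or $\sigma$, so the proof is complete.
\end{proof}

\end{document}
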